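\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathscr{X}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lap}{\square}

\title[Dual complexes of hyperk\"ahler degenerations]{Convergence of volume forms and the dual complex of a maximal degeneration of hyperk\"ahler manifolds}
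\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dual complex of a maximal degeneration of hyperk\"ahler manifolds of any known deformation type is homeomorphic to complex projective space, as predicted by Kontsevich and Soibelman. More precisely, for every deformation type satisfying the hyperk\"ahler SYZ conjecture, we construct a homeomorphism from the dual complex to the base of a Lagrangian fibration on a deformation of the general fiber. It is obtained by computing the limit of the Calabi-Yau measures in two different complex structures.
\end{abstract}

\maketitle

\section{Introduction}

A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form $\Omega$. Its dimension is an even number $N=2n$, and its second cohomology carries the Beauville-Bogomolov form $q$. The volume form $\Omega^n\wedge\overline{\Omega}{}^n$, scaled to have mass one, is its canonical measure. The known examples belong to the deformation types $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ and $\mathrm{OG10}$.

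When such manifolds degenerate, the way in which the components of the limit meet is recorded by a cell complex, the dual complex. For a maximal degeneration of K3 surfaces this complex is a $2$-sphere \cite{Kul}. Kontsevich and Soibelman \cite{KS01,KS06} predicted that in higher dimensions the sphere is replaced by $\P^n(\C)$. The prediction is stated as a conjecture on dual complexes in \cite[Section 1.5]{MMS}.

By a \emph{maximal degeneration} we mean a flat projective morphism $\X\to\D$ to the disk such that
\begin{itemize}
\item the fibers $X_t$, for $t\neq0$, are hyperk\"ahler manifolds of dimension $N=2n$;
\item the central fiber $\X_0$ is reduced, the pair $(\X,\X_0)$ is dlt, and $K_\X\sim_\Q0$;
\item the dual complex $\Delta$ of $\X_0$ has dimension $N$.
\end{itemize}
The second condition can be arranged by a finite base change and a modification of the central fiber. The third then says that the monodromy on $H^2$ is of type III \cite{KLSV}. The complex $\Delta$ is the essential skeleton of the family \cite{NX}.

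\begin{mainthm}\label{ThmKnown}
Let $\X\to\D$ be a maximal degeneration whose general fiber is of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ or $\mathrm{OG10}$. Then $\Delta$ is homeomorphic to $\P^n(\C)$.
\end{mainthm}

The theorem applies, for instance, to all maximal degenerations of Fano varieties of lines on cubic fourfolds and of double EPW sextics. It also has a consequence for log-Calabi-Yau pairs: the dual complex of each component of $\X_0$, with its natural boundary, is a homotopy sphere (Corollary \ref{CorLinks}).

Nicaise and Xu \cite{NX} showed that $\Delta$ is a pseudomanifold. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} showed that it has the rational cohomology of $\P^n(\C)$. Brown and Mazzon \cite{BM} found the homeomorphism type for Hilbert schemes and generalized Kummer varieties of degenerating surfaces, using the construction of these families from products. To our knowledge these were the only higher-dimensional families for which it was known. On the metric side, the limits of collapsing Lagrangian fibrations are identified with their bases in \cite{GW,GTZ,TZ,Sze}, and related to polarized degenerations in \cite{OO}. These works do not compare the limit with $\Delta$. The metric SYZ theorem \cite{Li,BL} describes the Ricci-flat metrics over an open subset of $\Delta$ of full measure, which does not determine the topology of $\Delta$.

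Our main tool is the convergence of volume forms studied by Boucksom and Jonsson \cite{BJ} and, for log-Calabi-Yau pairs, by Shivaprasad \cite{Shi}. In logarithmic polar coordinates, the canonical measures $\mu_t$ of the fibers converge to a Lebesgue-type measure $\mu_0$ on $\Delta$. We compute the same limit in a second complex structure and compare the two answers. This needs the following property of the deformation type.

\smallskip
\noindent\textbf{(SYZ)} \emph{If $M$ is a hyperk\"ahler manifold of this type and $\Pic(M)\simeq\Z$ is generated by a nef line bundle with $q=0$, then this line bundle is semiample.}
\smallskip

Property (SYZ) is a theorem for the known types (see Section \ref{SecCons}). A recent preprint \cite{OAI} proves, for every deformation type, that nef line bundles with nonzero isotropic class are semiample. Theorem \ref{ThmKnown} does not depend on that preprint.

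\begin{mainthm}\label{ThmBase}
Let $\X\to\D$ be a maximal degeneration whose deformation type satisfies (SYZ). Then there are a hyperk\"ahler manifold $M$ of this type, a Lagrangian fibration $h:M\to B$ onto a normal projective variety, and a homeomorphism
$$\Psi:\Delta\longrightarrow B.$$
The map $\Psi$ is $\frac12$-H\"older on each face, and $\Psi_*\mu_0=h_*\mu$, where $\mu$ is the canonical measure of $M$.
\end{mainthm}

Theorem \ref{ThmKnown} follows because $B=\P^n$ for the known types. Together with \cite{OAI}, Theorem \ref{ThmBase} also settles the conjecture for all fourfolds (Corollary \ref{CorFour}).

The proof starts with a hyperk\"ahler rotation, as in \cite{GW,GTZ,OO}. It turns a sequence of fibers of $\X$ into Lagrangian fibrations $h_k$ that converge to $h$. A length-area argument, in the spirit of \cite{LT}, shows that $h_k$ converges over each maximal face $\sigma$ to a H\"older map $\Psi_\sigma:\sigma\to B$. By the convergence of measures, these maps send $\mu_0$ to $h_*\mu$.

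The main difficulty is injectivity at points lying under singular fibers. We show that the tropicalization of a rational function on $\X$ agrees almost everywhere with a difference of bounded quasi-psh functions for the \emph{rotated} complex structure. Near a fiber, such a function is close to its value on the fiber outside a set that is smaller than every power of the distance. A H\"older map that preserves measure cannot send a neighborhood of a point into so small a set. This upgrades equality almost everywhere to equality everywhere.

We leave two questions open. We do not prove that $\Delta$ is PL homeomorphic to $\P^n(\C)$, which is the stronger alternative in \cite{MMS}. For an unknown deformation type of dimension at least six, we only reduce the conjecture to the expectation that the base of a Lagrangian fibration is $\P^n$.

\subsection*{Structure of the paper}
Section \ref{SecDual} recalls the dual complex and its limit measure. Section \ref{SecRot} constructs the fibrations $h_k$ and estimates the Ricci-flat metrics. Section \ref{SecConv} constructs the maps $\Psi_\sigma$ and the quasi-psh functions. The theorems are proved in Section \ref{SecHomeo}. The letters $C$ and $c$ denote positive constants that do not depend on $t$ or $k$.

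\section{The dual complex associated to a maximal degeneration}\label{SecDual}

In this section we collect the facts about $\X$ that do not involve a metric. After shrinking $\D$, fix an embedding $\X\subset\P^r\times\D$ and put $\L=\mathcal O(1)$. A \emph{polynomial section} is a nonzero section of some $\L^m$ given by a homogeneous polynomial with coefficients in $\C[t]$. A \emph{rational function} is a quotient of two polynomial sections of the same degree.

\subsection{The dual complex}
The strata of $\X_0$ are the irreducible components of the intersections of its components. The pair $(\X,\X_0)$ is snc at the generic point of each stratum, and a stratum of codimension $l+1$ in $\X$ gives an $l$-dimensional simplex of $\Delta$. We call the $N$-dimensional faces \emph{maximal} and the $(N-1)$-dimensional faces \emph{walls}.

\begin{lem}\label{LemPseudo}
Every face lies in a maximal face, and every wall lies in at most two. Any two maximal faces containing a given face are joined by a chain of maximal faces in which consecutive members share a wall containing that face.
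\end{lem}
\begin{proof}
By adjunction, each stratum $W$ carries a boundary $D_W$ such that $(W,D_W)$ is a projective dlt pair with $K_W+D_W\sim_\Q0$, whose lc centers are the smaller strata \cite[Theorem 4.19]{Kol}. The minimal lc centers of such a pair are $\P^1$-linked \cite[Theorem 4.40]{Kol}. So they have the same dimension, and if they are points then any two are joined by a chain of one-dimensional strata in $W$. As $\X_0$ is connected and has a zero-dimensional stratum, this gives the first and last assertions. If $W$ is a curve then $\deg D_W\le2$, which gives the second.
\end{proof}

\subsection{Local Log coordinates}
Let $\sigma=\{y\in\R^{N+1}_{\geq0}:\sum y_i=1\}$ be a maximal face and $p_\sigma\in\X_0$ the corresponding point. The components of $\X_0$ through $p_\sigma$ have local equations $z_0,\dots,z_N$ that are rational functions, and we may take $z_0=t/(z_1\cdots z_N)$. After rescaling $t$ and the $z_i$, we may assume that the $z_i$ are coordinates near the closed unit polydisk, that this polydisk meets no other component, and that the polydisks of different faces are disjoint.

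Let $T_{\sigma,t}$ be the intersection of $X_t$ with the polydisk. Writing
$$z_i=|t|^{y_i}e^{\ii\vartheta_i}$$
identifies $T_{\sigma,t}$ with $\sigma\times\T$, where $\T$ is the torus of the angles $\vartheta_1,\dots,\vartheta_N$. The projection to $\sigma$ is the local Log map. Let $d\vartheta$ be the Haar probability measure of $\T$.

A point $y\in\sigma$ defines the valuation $v_y(\sum a_\alpha z^\alpha)=\min\{\langle\alpha,y\rangle:a_\alpha\ne0\}$. It depends only on the point of $\Delta$, it is continuous in $y$, and distinct points of $\Delta$ give distinct valuations on rational functions \cite{NX}. For almost every $y$ the minimum is attained by a single monomial. Hence, for each rational function $G$,
\begin{equation}\label{EqTrop}
\frac{\log|G|}{\log|t|}\longrightarrow v_y(G)\qquad\text{almost everywhere on }\sigma\times\T\text{ as }t\to0.
\end{equation}

Fixing all the coordinates except $z_i$ and $z_j$ cuts out an annulus in $T_{\sigma,t}$. We call it an \emph{edge annulus}, since it lies over a segment parallel to an edge of $\sigma$. It is contained in a one-dimensional component of the intersection of $X_t$ with $N-1$ hypersurfaces of fixed degrees. By B\'ezout's theorem, \emph{every edge annulus lies in an algebraic curve of $X_t$ of degree at most $C$.}

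\subsection{Convergence of measure}
We use the convergence theorem of \cite{BJ,Shi} in the following form.

\begin{prop}\label{PropMeasure}
The $\mu_t$-measure of $X_t\setminus\bigcup_\sigma T_{\sigma,t}$ tends to $0$. On $T_{\sigma,t}$, the density of $\mu_t$ with respect to $dy\,d\vartheta$ lies between $C^{-1}$ and $C$, and tends almost everywhere to a constant $c_\sigma>0$.
\end{prop}
\begin{proof}
Choose a generator of $mK_{\X/\D}$ for a suitable $m$. It induces a multiple of $\mu_t$ on each $X_t$. On the polydisk it is a unit times $(d\log z_1\wedge\dots\wedge d\log z_N)^{\otimes m}$. So the induced measure on $T_{\sigma,t}$ is $(\log|t|^{-1})^Ndy\,d\vartheta$ times a positive continuous function on the polydisk, and over the interior of $\sigma$ this function tends to its value at $p_\sigma$.

Now take a log resolution that is an isomorphism over the snc locus. Its exceptional divisors have positive log discrepancy. The complement of the polydisks is therefore covered by finitely many charts, each meeting at most $N$ components of log discrepancy zero. By the local computation in \cite[Lemma 3.5]{BJ} or \cite[Section 4.3]{Shi}, such a chart has mass $O((\log|t|^{-1})^{N-1})$. Dividing by the total mass gives the result.
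\end{proof}

The limit measure $\mu_0$ is the probability measure on $\Delta$ equal to $c_\sigma\,dy$ on each maximal face.

\section{The Lagrangian fibration associated to a maximal degeneration}\label{SecRot}

In this section we rotate a sequence of fibers of $\X$ into a convergent sequence of Lagrangian fibrations. We use the following standard results. The first two concern a connected component of the moduli space of marked hyperk\"ahler manifolds.
\begin{itemize}
\item[(H1)] The period map is a surjective local isomorphism \cite{Huy}.
\item[(H2)] Two marked manifolds with the same period have the same positive cone. If they have a K\"ahler class in common, they are isomorphic \cite{Ver13,Mar11}.
\item[(H3)] A class in the positive cone is K\"ahler if it is positive on all rational curves \cite{Bou}.
\item[(H4)] A semiample line bundle with nonzero isotropic class defines a Lagrangian fibration, with connected fibers, onto a normal projective variety $B$ of dimension $n$. For an embedding $B\subset\P^d$, the map to $\P^d$ extends to a family of Lagrangian fibrations over the small deformations on which the class stays of type $(1,1)$ \cite{Mat99,Mat16}.
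\end{itemize}

\subsection{Periods and K\"ahler classes}
Pull the family back to the upper half plane by $t=e^{2\pi\ii\tau}$, and identify the groups $H^2(X_\tau,\Z)$ with one lattice $\Lambda$. Let $\lambda=c_1(\L)$, and let $\Pi\subset\Lambda$ consist of the classes that are of type $(1,1)$ for all $\tau$. The form $q$ is nondegenerate on $\Pi$, with one positive direction.

\begin{lem}\label{LemKahler}
There is an open convex cone $\mathcal A\subset\Pi_\R$ containing $\lambda$ such that the following holds for all $\tau$ outside a countable set. The classes in $\mathcal A$ are ample on $X_\tau$. A real $(1,1)$-class $\alpha$ on $X_\tau$ has the same degree on every curve as its orthogonal projection to $\Pi_\R$. If this projection lies in $\mathcal A$ and $q(\alpha)>0$, then $\alpha$ is K\"ahler.
\end{lem}
\begin{proof}
Choose finitely many classes in $\Pi$ that are ample on one fiber and span a cone whose interior $\mathcal A$ contains $\lambda$. They come from line bundles on the family over the half plane, so they are ample on all but countably many fibers. Outside another countable set we have $\Pic(X_\tau)=\Pi$. Then the class of every curve is $q$-dual to an element of $\Pi_\Q$, and the remaining assertions follow from (H3).
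\end{proof}

The logarithm of the unipotent part of the monodromy kills $\Pi$, and its square is nonzero \cite{KLSV}. It therefore has the form $x\mapsto q(x,e)\xi-q(x,\xi)e$, where $e\in\Pi^\perp$ is primitive and isotropic, and $\xi\in\Pi_\Q^\perp$ satisfies $q(\xi,e)=0$ and $q(\xi)>0$. Choose an isotropic $f\in\Pi^\perp_\Q$ with $q(e,f)=1$, and put $V=\{e,f\}^\perp\subset\Lambda_\Q$. We may assume $\xi\in V$. Normalize the symplectic form of $X_\tau$ by $q([\Omega_\tau],e)=1$. The nilpotent orbit theorem \cite{Sch} gives
$$[\Omega_\tau]=f+v-\tfrac12q(v)e,\qquad v=v(\tau)=\tau\xi+v_0+o(1)\in V_\C$$
as $\Im\tau\to\infty$. Here $v$ is orthogonal to $\Pi$.

We make two generic choices.
\begin{itemize}
\item Choose $a\in\R$ so that $v_1:=a\xi+\Re v_0$ satisfies $q(v_1,\xi)\notin\Q$.
\item Choose $w\in V_\R\cap\xi^\perp$ close to a positive multiple of $\lambda$, so that $q(w)=q(\xi)$, the projection of $w$ to $\Pi_\R$ lies in $\mathcal A$, and $w$ is not orthogonal to any nonzero vector of the rational space $V\cap\xi^\perp$.
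\end{itemize}
Take $\tau_k=a+\ii s_k$ outside the countable set of Lemma \ref{LemKahler}, with $s_k\to\infty$. Write $t_k$, $X_k$, $\Omega_k$, $\mu_k$ for the corresponding objects, and $v(\tau_k)=v_k'+\ii v_k''$. Then $\log|t_k|^{-1}=2\pi s_k$, $v_k'\to v_1$ and $v_k''/s_k\to\xi$. Moreover
\begin{equation}\label{EqPeriod}
\Re[\Omega_k]=f+v_k'+\tfrac12\big(q(v_k'')-q(v_k')\big)e,\qquad \Im[\Omega_k]=v_k''-q(v_k',v_k'')e.
\end{equation}

Let $w_k$ be the projection of $w$ to $(v_k'')^\perp$. Let $\lambda_k$ be the positive multiple of $w_k-q(w_k,v_k')e$ with $q(\lambda_k)=s_k^{-2}q(v_k'')$. Then $\lambda_k$ is orthogonal to $e$ and to $[\Omega_k]$, and $\lambda_k\to w-q(w,v_1)e$. By Lemma \ref{LemKahler}, $\lambda_k$ is a K\"ahler class on $X_k$ for large $k$.

\subsection{The hyperk\"ahler rotation}
Let $J_k$ be the complex structure of $X_k$, and let $g_k$ be the Ricci-flat metric in the class $\lambda_k/s_k$. By the normalization of $\lambda_k$, it is part of a hyperk\"ahler structure $(g_k,I_k,J_k,K_k)$ with
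$$[\omega_{J,k}]=s_k^{-1}\lambda_k,\qquad \omega_{K,k}+\ii\,\omega_{I,k}=\ii\,s_k^{-2}\Omega_k.$$
Its normalized volume is $\mu_k$. Lemma \ref{LemKahler} and the degree bound for edge annuli give
\begin{gather}
\text{every edge annulus in $X_k$ has $g_k$-area at most }C/s_k,\label{EqArea}\\
\text{for each $m$ there is $C_m$ such that }C_ms_k[\omega_{J,k}]-m\lambda\text{ is K\"ahler.}\label{EqClass}
\end{gather}
Indeed, the projections of the $\lambda_k$ converge to a point of the open cone $\mathcal A$. The $I_k$-holomorphic symplectic form that we use is $\Theta_k=s_k(\omega_{J,k}+\ii\,\omega_{K,k})$.

\begin{prop}\label{PropRot}
There are a hyperk\"ahler manifold $(M,I,\Theta)$ with $\Pic(M)=\Z e$ and $e$ nef, a Lagrangian fibration $h:M\to B\subset\P^d$, and diffeomorphisms $X_k\simeq M$ for large $k$, under which the following hold.
\begin{enumerate}
\item $I_k\to I$ and $\Theta_k\to\Theta$ smoothly. In particular $\mu_k\to\mu$ smoothly.
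\item There are $I_k$-holomorphic maps $h_k:M\to\P^d$, Lagrangian fibrations onto their images, with $h_k\to h$ smoothly.
\item We have
$$\omega_{I,k}=\eta_k+s_k^{-2}\chi_k+dd^c_{I_k}\varphi_k,\qquad\sup\varphi_k=0.$$
Here $\eta_k=c_kh_k^*\omega_{FS}$, the constants $c_k$ have a positive limit, and the $\chi_k$ are $I_k$-K\"ahler forms converging smoothly to a K\"ahler form.
\end{enumerate}
\end{prop}
\begin{proof}
The classes $[\Theta_k]=\lambda_k-\ii s_k^{-1}\Im[\Omega_k]$ are orthogonal to $e$. They converge to the period
$$\big(w-q(w,v_1)e\big)-\ii\big(\xi-q(\xi,v_1)e\big).$$
By (H1) this is the period of a marked manifold $M$ in the component that contains the $(X_k,I_k)$.

Suppose that $xf+u+x'e$, with $x,x'\in\Q$ and $u\in V$, is orthogonal to this period. The imaginary part gives $q(u,\xi)=x\,q(\xi,v_1)$. By the choice of $a$, we get $x=0$ and $u\in\xi^\perp$. The real part then gives $q(u,w)=0$, so $u=0$. Thus $\Pic(M)=\Z e$. Every curve class is dual to a multiple of the isotropic class $e$, so by (H3) the K\"ahler cone of $M$ is its positive cone.

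Let $M_k$ be the small deformation of $M$ with period $[\Theta_k]$. Fix $R$ so large that $\kappa=f+v_1+Re$ has $q(\kappa)>0$, and put $\kappa_k=f+v_k'+Re$. By \eqref{EqPeriod},
$$[\omega_{I,k}]=c_k'e+s_k^{-2}\kappa_k,\qquad c_k'\to\tfrac12q(\xi)>0.$$
So $\kappa_k$ is of type $(1,1)$ on $M_k$, and $q(\kappa_k,[\omega_{I,k}])>0$. By (H2), $[\omega_{I,k}]$ lies in the positive cone of $M_k$, and hence so does $\kappa_k$. In the limit, $\kappa$ lies in the positive cone of $M$ and is K\"ahler. Since $q(e,\kappa)=1$, the class $e$ is nef on $M$.

Now (SYZ) and (H4) give $h$ and its deformations $h_k:M_k\to\P^d$, with $h_k^*\omega_{FS}$ representing a fixed positive multiple of $e$. By the stability of K\"ahler metrics under deformation, $\kappa_k$ contains a K\"ahler form $\chi_k$ on $M_k$, and these forms can be chosen to converge. Therefore $[\omega_{I,k}]$ is K\"ahler on $M_k$, and (H2) gives $(X_k,I_k)\simeq M_k$. A smooth trivialization of the Kuranishi family gives the diffeomorphisms, and (3) follows from the $dd^c$-lemma.
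\end{proof}

From now on we identify $X_k$ with $M$, and write $\eta=\lim\eta_k$.

\subsection{Estimates for the Ricci-flat metrics}
For a fixed fibration, the estimates below are due to Gross, Tosatti and Zhang \cite{GTZ} and to Hein and Tosatti \cite{HT}. Our complex structures vary, so we include proofs, which follow theirs. Write $\omega_k=\omega_{I,k}$ and $\epsilon_k=s_k^{-2}$. Traces are taken with respect to $\omega_k$, and $\Lap=\tr dd^c_{I_k}$.

\begin{lem}\label{LemSchwarz}
We have $|\varphi_k|\le C$ and $|dh_k|_{g_k}\le C$.
\end{lem}
\begin{proof}
The forms $\eta_k+\epsilon_k\chi_k$ are at most $C\chi_k$, and $(I_k,\chi_k,\mu_k)$ converges smoothly. So there are $c$ and $C$ such that $\int e^{-c(\psi-\sup\psi)}d\mu_k\le C$ for all $(\eta_k+\epsilon_k\chi_k)$-psh functions $\psi$. The normalized Monge-Amp\`ere measure of $\varphi_k$ is $\mu_k$. In this situation \cite[Theorem A]{DGG} bounds $\varphi_k$ in terms of $c$, $C$ and $N$ alone.

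As $\omega_k$ is Ricci-flat, the Chern-Lu inequality gives $\Lap\log\tr\eta_k\ge-C\tr\eta_k$ wherever $\eta_k\neq0$. Also $\Lap\varphi_k\le N-\tr\eta_k$. The maximum principle for $\log\tr\eta_k-(C+1)\varphi_k$ now bounds $\tr\eta_k$.
\end{proof}

After passing to a subsequence, $\varphi_k$ converges in $L^1(M)$ to a bounded $\eta$-psh function $\varphi$.

Let $B^\circ\subset B$ be the dense Zariski open set of smooth points over which $h$ is a submersion. Near a point of $B^\circ$, choose a linear projection $\zeta$ from an affine chart of $\P^d$ to $\C^n$ that is a chart of $B$ near the closure of a small ball. We rescale it to be the unit ball $U$. For large $k$, the map $\zeta\circ h_k$ is a Lagrangian torus fibration $W_k\to U$, where $W_k$ converges to the corresponding open subset of $M$.

Choose convergent holomorphic sections of these fibrations. The holomorphic Arnold-Liouville theorem identifies $W_k$ with the quotient of $T^*U$ by a lattice spanned by exact forms $dZ_{1,k},\dots,dZ_{N,k}$. The holomorphic functions $Z_{j,k}$ can be taken to converge, say to $Z_j$. Write covectors as $\sum\theta_jdZ_{j,k}$, and put $\hat\theta=\theta/s_k$. Then $W_k$ is the quotient of $U\times\R^N$, with coordinates $(\zeta,\hat\theta)$, by $s_k^{-1}\Z^N$, and
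\begin{equation}\label{EqAction}
\omega_{J,k}+\ii\,\omega_{K,k}=\sum_jd\hat\theta_j\wedge dZ_{j,k}+s_k^{-1}\beta_k,
\end{equation}
where the $\beta_k$ are convergent $2$-forms on $U$. The leaves $\theta=\text{const}$ are complex submanifolds. So in the coordinates $(\zeta,\hat\theta)$ the structures $I_k$ are invariant under translation in $\hat\theta$, do not involve $s_k$, and converge.

\begin{lem}\label{LemLocal}
Along a subsequence, the structures $(g_k,I_k,J_k,K_k)$ converge smoothly on $U\times\R^N$, uniformly over compact subsets of $U$. The limit is a hyperk\"ahler structure that is invariant under all translations in $\hat\theta$ and satisfies $\omega_J+\ii\,\omega_K=\sum d\hat\theta_j\wedge dZ_j$. If $g_U$ is the quotient metric on $U$ and $\omega_U$ is its $(1,1)$-form, then
\begin{equation}\label{EqQuot}
h^*\omega_U\le\eta+dd^c_I\varphi\qquad\text{over }U.
\end{equation}
\end{lem}
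\begin{proof}
Let $Q_k$ be the $2$-form with constant coefficients in the $d\theta_j$ that represents $[\chi_k]$ on the fibers. It is a closed semipositive $(1,1)$-form, positive along the fibers. Put $\gamma_k=dd^c|\zeta|^2+\epsilon_kQ_k$. In the coordinates $(\zeta,\hat\theta)$ these K\"ahler forms are translation invariant and converge smoothly, so their curvatures are uniformly bounded. Moreover $\eta_k+\epsilon_k\chi_k\ge c\gamma_k$ on $W_k$. Hence
$$\Lap\log\tr\gamma_k\ge-C\tr\gamma_k,\qquad\Lap\varphi_k\le N-c\tr\gamma_k.$$
Lemma \ref{LemSchwarz} gives $\Lap\log(1-|\zeta|^2)\ge-C(1-|\zeta|^2)^{-2}$. For a large constant $A$, consider
$$\log\tr\gamma_k-A\varphi_k+2\log(1-|\zeta|^2)$$
on $W_k$. At its maximum we have $\tr\gamma_k\le C(1-|\zeta|^2)^{-2}$. Since $\varphi_k$ is bounded, the same estimate holds everywhere.

Both $\omega_k^N$ and $\gamma_k^N$ are comparable to $\epsilon_k^n\mu_k$, the former by the Fujiki relation. So $\omega_k$ and $\gamma_k$ are uniformly equivalent over compact subsets of $U$. The interior estimates for Ricci-flat K\"ahler metrics then bound all derivatives of $\omega_k$ in $(\zeta,\hat\theta)$. Together with \eqref{EqAction}, this gives a convergent subsequence. The limit is invariant because the period lattices $s_k^{-1}\Z^N$ become dense.

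Finally, $\omega_k\ge(1-o(1))(\zeta\circ h_k)^*\omega_U$ over compact subsets of $U$, while $\omega_k\to\eta+dd^c_I\varphi$ as currents on $M$. This gives \eqref{EqQuot}.
\end{proof}

We pass to a subsequence along which Lemma \ref{LemLocal} holds for countably many such balls covering $B^\circ$.

\begin{cor}\label{CorGreen}
If $u$ is a quasi-psh function on $(X_k,J_k)$ with $dd^c_{J_k}u\ge-A\omega_{J,k}$ and $\sup u=0$, then $\int|u|\,d\mu_k\le CA$.
\end{cor}
\begin{proof}
By Lemma \ref{LemLocal}, the part of $W_k$ over $\frac12U$ has diameter at most $C$, and its measure is at least $c$. Under nonnegative Ricci curvature, a ball of radius $C$ has normalized volume at most a constant divided by the diameter \cite[Lemma 3.2]{Tos}. So the diameters of the $g_k$ are bounded. The Green function for the normalized volume is then uniformly bounded below \cite{BaM}, and Green's formula gives the estimate.
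\end{proof}

\section{Convergence on the faces of the dual complex}\label{SecConv}

In this section we compare the two descriptions of $X_k$, first for the maps $h_k$ and then for rational functions. Write $T_{\sigma,k}=T_{\sigma,t_k}\simeq\sigma\times\T$, and embed $\P^d$ in a Euclidean space. A bar denotes the average over $\T$.

\subsection{Convergence of the fibrations}
\begin{prop}\label{PropPsi}
Along a subsequence, there are $\frac12$-H\"older maps $\Psi_\sigma:\sigma\to B$ such that $h_k(y,\vartheta)\to\Psi_\sigma(y)$ in $L^2(\sigma\times\T)$. They satisfy
\begin{equation}\label{EqPush}
\sum_\sigma(\Psi_\sigma)_*(\mu_0|_\sigma)=h_*\mu.
\end{equation}
In particular, their images cover $B$, and $\Psi_\sigma(y)\in B^\circ$ for almost every $y$.
\end{prop}
\begin{proof}
On an edge annulus use the conformal coordinates $(2\pi s_ky_i,\vartheta_i)$. By Lemma \ref{LemSchwarz} and \eqref{EqArea}, the Dirichlet energy of $h_k$ on the annulus is at most $C/s_k$. Equivalently,
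$$\iint\big(|\partial_{y_i}h_k|^2+s_k^2|\partial_{\vartheta_i}h_k|^2\big)\,dy_i\,d\vartheta_i\le C,$$
where the derivatives are taken along the annulus.

The first term and the Cauchy-Schwarz inequality give $|\bar h_k(y)-\bar h_k(y')|\le C|y-y'|^{1/2}$ when $y-y'$ is parallel to an edge. Any two points $y,y'\in\sigma$ are joined within $\sigma$ by at most $N$ such segments, each of length at most $C|y-y'|$. So the inequality holds for all $y$ and $y'$. The second term and the Poincar\'e inequality on $\T$ give $\|h_k-\bar h_k\|_{L^2}\le C/s_k$. The Arzel\`a-Ascoli theorem now provides $\Psi_\sigma$. It takes values in $B$ because $h_k\to h$ uniformly.

Let $\phi$ be a continuous function on $\P^d$. By Proposition \ref{PropRot}, $\int\phi\circ h_k\,d\mu_k$ tends to $\int\phi\circ h\,d\mu$. By Proposition \ref{PropMeasure}, it tends to $\sum_\sigma\int_\sigma\phi\circ\Psi_\sigma\,d\mu_0$. This proves \eqref{EqPush}. The last assertions hold because $h_*\mu$ has support $B$ and gives no mass to $B\setminus B^\circ$.
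\end{proof}

The maps $\Psi_\sigma$ are now fixed. Passing to further subsequences does not change them.

\subsection{Convergence of sections}
Let $S$ be a polynomial section of degree $m$. By \eqref{EqClass}, $\L^m|_{X_k}$ has a Hermitian metric $\|\cdot\|_k$ whose curvature is at most a constant times $s_k\omega_{J,k}$. For large $k$, put
$$u_k=\frac{\log\|S\|_k-\sup\log\|S\|_k}{\log|t_k|^{-1}}.$$
For some $A$ independent of $k$ we then have
\begin{equation}\label{EqU}
u_k\le0,\qquad dd^c_{J_k}u_k\ge-A\omega_{J,k},\qquad\int|u_k|\,d\mu_k\le C,
\end{equation}
the last by Corollary \ref{CorGreen}. The next lemma converts plurisubharmonicity for $J_k$ into plurisubharmonicity for $I$.

\begin{lem}\label{LemPsh}
Along a subsequence, $u_k\to F_S\circ h$ in measure on $M$, where $F_S\le0$ is a continuous function on $B^\circ$. The function $F_S\circ h+2A\varphi$ is $2A\eta$-psh on $h^{-1}(B^\circ)$, for the complex structure $I$.
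\end{lem}
\begin{proof}
Lift $u_k$ to $U\times\R^N$. By periodicity and \eqref{EqU}, the lifts are bounded in $L^1_{\mathrm{loc}}$. Their Laplacians are bounded below, for metrics that converge smoothly. So a subsequence converges in $L^1_{\mathrm{loc}}$. The limit is invariant under translations, hence is a function $F$ on $U$, and it satisfies $dd^c_JF\ge-A\omega_J$. Using periodicity again, $u_k-F\circ\zeta\circ h_k\to0$ in $L^1(\mu_k)$ over compact subsets of $U$.

The functions $x_j=\Im Z_j$ are real coordinates on $U$, and they are pluriharmonic for $I$. They are also pluriharmonic for $J$. Indeed, the contraction of the $J$-holomorphic symplectic form $\omega_K+\ii\,\omega_I$ with $\partial/\partial\hat\theta_j$ is of type $(1,0)$ for $J$. It is closed, because translations preserve the structure, and its real part is $dx_j$.

Let $\Hess F$ be the distributional Hessian in the coordinates $x$. For $E=I$ or $E=J$, and for every vector field $Y$, it follows that
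$$dd^c_EF(Y,EY)=\Hess F(Y,Y)+\Hess F(EY,EY),$$
where we normalize $d^c$ accordingly. If $Y$ is orthogonal to the fibers then $JY$ is tangent to them, since they are Lagrangian for $\omega_J$. Taking $E=J$ gives $\Hess F\ge-Ag_U$. In particular $F$ is locally semiconvex, hence continuous. Taking $E=I$ then gives $dd^c_IF\ge-2A\omega_U$, and \eqref{EqQuot} yields
$$dd^c_I(F\circ h)\ge-2A(\eta+dd^c_I\varphi).$$
A diagonal argument over the balls $U$ finishes the proof.
\end{proof}

By Propositions \ref{PropMeasure} and \ref{PropPsi}, and the continuity of $F_S$ on $B^\circ$, it follows that
\begin{equation}\label{EqUonT}
u_k\longrightarrow F_S\circ\Psi_\sigma\qquad\text{in measure on }\sigma\times\T.
\end{equation}

\begin{lem}\label{LemBounded}
The function $F_S$ is bounded.
\end{lem}
\begin{proof}
We first bound $\bar u_k$ from below on $\sigma$. Average the second inequality of \eqref{EqU} over edge annuli and use \eqref{EqArea}. This shows that on any segment parallel to an edge, the negative part of the second derivative of $\bar u_k$ has mass at most $C$. Put $\delta=1/(N(N+1))$. Since $\bar u_k\le0$, for each edge vector $E$ with $y,y+\delta E\in\sigma$ we get
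$$\bar u_k(y+bE)\le\tfrac12\bar u_k(y)+C\qquad\text{for }0\le b\le\delta/2.$$

Given $y\in\sigma$, we may assume that $y_0\ge1/(N+1)$. Let $E_1,\dots,E_N$ be the edge vectors leaving the vertex $y_0=1$. The box $y+\sum[0,\delta]E_i$ lies in $\sigma$. Applying the last inequality $N$ times gives $\bar u_k\le2^{-N}\bar u_k(y)+C$ on the box $y+\sum[0,\delta/2]E_i$, whose volume is fixed. But $\bar u_k$ is bounded in $L^1(\sigma)$, by \eqref{EqU} and Proposition \ref{PropMeasure}. Hence $\bar u_k(y)\ge-C$.

For a Borel set $Y\subset\sigma$, Fatou's lemma and \eqref{EqUonT} now give
$$\int_Y-F_S\circ\Psi_\sigma\,dy\le\liminf\int_Y-\bar u_k\,dy\le C\int_Ydy.$$
So $F_S\circ\Psi_\sigma\ge-C$ almost everywhere. By \eqref{EqPush} and continuity, $F_S\ge-C$ on $B^\circ$.
\end{proof}

\begin{prop}\label{PropDiff}
Let $G$ be a rational function. There are a constant $A'$, bounded $A'\eta$-psh functions $\psi,\psi'$ on $(M,I)$, and a continuous function $F$ on $B^\circ$, such that $\psi-\psi'=F\circ h$ almost everywhere on $M$ and
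$$F(\Psi_\sigma(y))=v_y(G)$$
for every maximal face $\sigma$ and almost every $y\in\sigma$.
\end{prop}
\begin{proof}
Write $G=S/S'$, and define $u_k$ and $u_k'$ from $S$ and $S'$ with the same metrics. Then $u_k'-u_k=\log|G|/\log|t_k|+b_k$ for constants $b_k$. By \eqref{EqTrop} and \eqref{EqUonT}, along a subsequence $b_k$ has a finite limit $b_\infty$, and $F=F_{S'}-F_S-b_\infty$ satisfies the displayed identity. Take $\psi=F_{S'}\circ h+2A\varphi-b_\infty$ and $\psi'=F_S\circ h+2A\varphi$. By Lemmas \ref{LemPsh} and \ref{LemBounded}, these functions are bounded and $2A\eta$-psh outside a proper analytic subset of $M$. So they extend across it.
\end{proof}

\section{The dual complex as the base of the fibration}\label{SecHomeo}

In this section we show that the maps $\Psi_\sigma$ are injective and glue together, and we deduce the results of the introduction.

\subsection{Psh functions near a fiber}
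We use the uniform form of Skoda's theorem \cite{Zer}. There are $c$ and $C$ such that every psh function $u\le0$ on the ball of radius $2$ in $\C^N$, with supremum at least $-1$ on the unit ball, satisfies $\int_{|z|<1}e^{-cu}\le C$.

\begin{lem}\label{LemThin}
Let $b\in B$, and let $u$ be a bounded psh function on a neighborhood of $h^{-1}(b)$ in $M$. Then $u$ has a constant value $u(b)$ on $h^{-1}(b)$. For all $\delta>0$ and $l>0$,
$$\mu\{p:\dist(h(p),b)\le\rho,\ |u(p)-u(b)|>\delta\}=O(\rho^l)\qquad\text{as }\rho\to0.$$
\end{lem}
\begin{proof}
The fiber $Y=h^{-1}(b)$ is a compact connected analytic set, so $u$ is constant on it. By the \L ojasiewicz inequality, $\dist(p,Y)$ is at most a constant times a positive power of $\dist(h(p),b)$. It is therefore enough to prove the estimate with the condition $\dist(p,Y)\le\rho$ instead. Put
$$m(\rho)=\rho+\sup_{\dist(p,Y)\le\rho}u(p)-u(b).$$
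By upper semicontinuity, $m(\rho)\to0$. So for small $\rho$ only the points where $u<u(b)-\delta$ contribute.

Cover $Y$ by finitely many charts. For $p\in Y$, let $S_p(\rho)$ be the supremum of $u$ on the coordinate ball of radius $\rho$ about $p$. It is a convex function of $\log\rho$, and $u(b)\le S_p(\rho)\le u(b)+m(C\rho)$. Comparing its slopes on $[\rho,2\rho]$ and $[\rho,\sqrt\rho]$ gives
$$S_p(2\rho)-S_p(\rho)\le d(\rho):=\frac{2\log2}{\log\rho^{-1}}\,m(C\sqrt\rho).$$
Apply Skoda's theorem to $(u-S_p(2\rho))/d(\rho)$ on the rescaled ball. The part of the ball of radius $\rho$ where $u<u(b)-\delta$ then has measure at most $C\rho^{2N}e^{-c\delta/d(\rho)}$, uniformly in $p$. Since $d(\rho)\log\rho^{-1}\to0$, the exponential is $O(\rho^l)$ for every $l$. The $c\rho$-neighborhood of $Y$ is covered by $O(\rho^{-2N})$ such balls, and the lemma follows.
\end{proof}

\subsection{The homeomorphism}
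\begin{prop}\label{PropInj}
Let $\sigma,\sigma'$ be maximal faces, possibly equal. If $\Psi_\sigma(y)=\Psi_{\sigma'}(y')$, then $y$ and $y'$ are the same point of $\Delta$.
\end{prop}
\begin{proof}
Put $b=\Psi_\sigma(y)$. Let $G$ be a rational function, and take $\psi,\psi',F$ from Proposition \ref{PropDiff}. Near $h^{-1}(b)$ the form $A'\eta$ has a smooth potential pulled back from $\P^d$. Adding it to $\psi$ and $\psi'$ gives bounded psh functions $u$ and $u'$ with $u-u'=F\circ h$ almost everywhere.

Fix $\delta>0$. The points of $\sigma$ within distance $c\rho^2$ of $y$ form a set of $\mu_0$-measure at least $c\rho^{2N}$. By the H\"older estimate, $\Psi_\sigma$ sends them to within distance $\rho$ of $b$. For small $\rho$, the function $F\circ\Psi_\sigma$ is within $\delta$ of $v_y(G)$ at almost all of them, because $v_y(G)$ is continuous in $y$. Hence \eqref{EqPush} gives
$$\mu\{p:\dist(h(p),b)\le\rho,\ |u(p)-u'(p)-v_y(G)|\le\delta\}\ge c\rho^{2N}.$$
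Apply Lemma \ref{LemThin} to $u$ and $u'$ with $l=2N+1$. For small $\rho$, the set above must contain a point where $|u-u(b)|\le\delta$ and $|u'-u'(b)|\le\delta$. Letting $\delta\to0$ gives
$$v_y(G)=u(b)-u'(b).$$
The same argument applies to $y'\in\sigma'$, with the same $u$ and $u'$. Thus $v_y(G)=v_{y'}(G)$ for every $G$, and so $y=y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBase}]
Let $y$ be an interior point of a wall shared by two maximal faces $\sigma$ and $\sigma'$, and suppose that $b=\Psi_\sigma(y)$ differs from $\Psi_{\sigma'}(y)$. By Lemma \ref{LemPseudo}, no third maximal face contains $y$. Proposition \ref{PropInj} then shows that $b$ lies in none of the compact sets $\Psi_{\sigma''}(\sigma'')$ with $\sigma''\ne\sigma$. The images of all the maximal faces cover $B$, so $\Psi_\sigma(\sigma)$ is a neighborhood of $b$. Since $\Psi_\sigma$ is a homeomorphism onto its image, excision gives
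$$H_N(B,B\setminus\{b\})\simeq H_N(\sigma,\sigma\setminus\{y\})=0.$$
This is impossible, since the fundamental class of a projective variety of real dimension $N$ is nonzero in the local homology at every point.

Thus $\Psi_\sigma=\Psi_{\sigma'}$ on the interior of each common wall, and by continuity on the whole wall. By the chain property in Lemma \ref{LemPseudo}, the maps agree on every common face. They define a continuous map $\Psi:\Delta\to B$. It is surjective by Proposition \ref{PropPsi} and injective by Proposition \ref{PropInj}. As $\Delta$ is compact, $\Psi$ is a homeomorphism. The H\"older estimate and the equality of measures are part of Proposition \ref{PropPsi}.
\end{proof}

\subsection{Consequences}\label{SecCons}
\begin{proof}[Proof of Theorem \ref{ThmKnown}]
On a hyperk\"ahler manifold of known type, a nef line bundle with primitive isotropic class defines a Lagrangian fibration onto $\P^n$ on some bimeromorphic hyperk\"ahler model. This is proved in \cite{Mar14,Yos,Mat17} for the types $\mathrm{K3}^{[n]}$ and $\mathrm{Kum}_n$, in \cite{MR} for $\mathrm{OG6}$, and in \cite{MO} for $\mathrm{OG10}$. If the line bundle generates the Picard group, then by (H3) the K\"ahler cone is the whole positive cone. The bimeromorphic map then preserves a K\"ahler class and is an isomorphism. So (SYZ) holds, and the manifold $M$ of Proposition \ref{PropRot} has base $B=\P^n$. Now apply Theorem \ref{ThmBase}.
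\end{proof}

\begin{cor}\label{CorFour}
For a maximal degeneration of hyperk\"ahler fourfolds satisfying (SYZ), the complex $\Delta$ is homeomorphic to $\P^2(\C)$. With \cite{OAI}, this covers all hyperk\"ahler fourfolds.
\end{cor}
\begin{proof}
For $z\in\C$, the form $\Theta+z\eta$ defines a complex structure on $M$ for which $h$ is still a holomorphic Lagrangian fibration onto $B$ \cite{Ver15}. It is K\"ahler for small $z$. For a dense set of $z$ there is a rational $(1,1)$-class $\alpha$ with $q(\alpha,e)=1$. Adding a large multiple of $e$ to $\alpha$ gives a class of positive square, so the manifold is then projective \cite{Huy}. The base of a Lagrangian fibration on a projective hyperk\"ahler fourfold is $\P^2$ \cite{Ou,HX}. Hence $B\simeq\P^2$.
\end{proof}

Koll\'ar and Xu \cite{KX} asked whether the dual complex of a log-Calabi-Yau pair is a finite quotient of a sphere. The strata of $\X_0$ give the following evidence.

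\begin{cor}\label{CorLinks}
In the setting of Theorem \ref{ThmKnown}, let $W$ be a stratum of positive dimension. The dual complex of $(W,D_W)$ has the integral homology of $S^{\dim W-1}$. If $W$ is a component of $\X_0$, it is homotopy equivalent to $S^{N-1}$.
\end{cor}
\begin{proof}
This dual complex is the link of the face of $W$ in the topological manifold $\Delta$. The first claim follows by computing local homology. For a vertex, the inclusion of a small punctured cone neighborhood in a larger one is a homotopy equivalence, and it factors through a punctured $N$-ball. So for $N>2$ the link is a simply connected homology sphere, hence a homotopy sphere. For $N=2$ it is a circle.
\end{proof}

\end{document}
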